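\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb E}
\newcommand{\PM}{\mathcal P}
\newcommand{\ee}{\mathrm e}

\title{Approximating the logarithm of the permanent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known deterministic polynomial-time algorithms for the permanent of a
nonnegative $n\times n$ matrix have an error that is measured against $n$. The
best approximation factor is $\exp\{n/(\log n)^{1-o(1)}\}$, which may be far
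larger than the permanent itself.

We give an algorithm whose error does not depend on the dimension. For every
fixed $p>1$ it finds, in deterministic polynomial time and up to a factor
$1-\delta$, a number between the $l_p$ norm and the $l_1$ norm of the vector of
the $n!$ terms of the permanent.

Consequently, the logarithm of the number of perfect matchings in a bipartite
graph has a deterministic polynomial-time approximation scheme. If the graph
has $X$ perfect matchings, we approximate $X$ within a factor $X^{o(1)}$.
\end{abstract}

\section{Introduction}

For a nonnegative $n\times n$ matrix $A=(a_{ij})$ and $p\ge 1$, put
\[
\per_p(A)=\Big(\sum_{\sigma\in S_n}\ \prod_{i=1}^n a_{i\sigma(i)}^p\Big)^{1/p}.
\]
This is a nonincreasing function of $p$, and $\per_1(A)=\per(A)$ is the
permanent. We always assume $\per(A)>0$, which is easy to test.

The central open problem about approximating the permanent is whether this can
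be done within a factor $1+\delta$ in deterministic polynomial time. The usual
way to relax the problem is to let the factor grow with $n$. We relax the
exponent instead.

\begin{question}\label{q}
For which $p$ can one find, deterministically and in polynomial time, a number
between $(1-\delta)\per_p(A)$ and $\per(A)$?
\end{question}

The case $p=\infty$ is the assignment problem, and the case $p=1$ is the open
problem above. For a zero-one matrix $\per_p(A)=\per(A)^{1/p}$, so the question
asks for the logarithm of the number of perfect matchings within a factor $p$.

Three lines of earlier work are relevant.
\begin{enumerate}
\item
With randomness, the case $p=1$ was solved by Jerrum, Sinclair, and Vigoda
\cite{JSV}.
\item
Deterministic algorithms begin with the factor $\ee^n$ of Linial,
Samorodnitsky, and Wigderson \cite{LSW}. Samorodnitsky \cite{Sam} gained a
factor $\exp\{\Omega(n/\log n)\}$ by comparing the permanent of a matrix with
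that of an entrywise power. His paper suggested Question~\ref{q}. The base of
the exponent was lowered to $2$ in \cite{GS}, to $\sqrt2$ in \cite{AR}, and
below $\sqrt 2$ in \cite{Anari,NP}. Recently Dong and Jain \cite{DJ} obtained
the factor $(1+\epsilon)^n$, and Kudria, Luo, and Majid \cite{KLM} obtained
$\exp\{O(n(\log\log n)^2/\log n)\}$. These two papers are the closest to ours.

None of these guarantees answers Question~\ref{q} for a finite $p$. For
instance, none of them distinguishes a graph with $2^{\sqrt n}$ perfect
matchings from a graph with $2^{n^{0.9}}$.
\item
Barvinok and Samorodnitsky \cite{BS} gave randomized estimates for the logarithm
of the size of a combinatorial family. For the bases of one matroid, Anari,
Oveis Gharan, and Vinzant \cite{AOV} approximate this logarithm
deterministically within a factor $2$. We know of no earlier deterministic
constant-factor result for perfect matchings. The Bethe approximation does not
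give one, since it equals $1$ on every disjoint union of even cycles.
\end{enumerate}

We answer Question~\ref{q} for all $p>1$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given a nonnegative rational matrix
$A$ and numbers $1<p\le2$ and $0<\delta<1$, returns a number $L$ with
\[
(1-\delta)\,\per_p(A)\ \le\ L\ \le\ \per(A).
\]
Its running time is $F(p)$ times a fixed polynomial in $1/\delta$ and the bit
length of $A$, where $F(p)=\exp\exp\exp\{O(1/(p-1))\}$.
\end{theorem}

The case $p=1$ remains open, and $F$ grows much too fast for the theorem to
reach it.

\subsection{Counting perfect matchings}

Choose a permutation $\sigma$ with probability proportional to
$\prod_i a_{i\sigma(i)}$, and let $H(A)$ be its entropy. All logarithms are
natural. Theorem~\ref{thm:main} lets us replace the dimension by the entropy in
the approximation factor.

\begin{corollary}\label{cor:main}
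Fix $0<\epsilon<1$. In deterministic polynomial time one can approximate
\begin{enumerate}
\item the permanent of a nonnegative matrix within a factor
$(1+1/n)\,\ee^{\epsilon H(A)}$;
\item the permanent of a nonnegative integer matrix within a factor
$\per(A)^{\epsilon}$.
\end{enumerate}
The time is still polynomial for $\epsilon=C/\log\log\log n$, where $C$ is a
suitable constant.
\end{corollary}

\begin{proof}
Let $w=\E\sum_i\log a_{i\sigma(i)}$. Then $\log\per(A)=H(A)+w$, and the Gibbs
variational principle gives $p\log\per_p(A)\ge H(A)+pw$. Hence
$\per_p(A)\ge \ee^{-(p-1)H(A)}\per(A)$. This proves the first claim.

For an integer matrix, $\per_p(A)\ge\per(A)^{1/p}$. Take $p=1+\epsilon/2$ and
$\delta=\epsilon/4$, and return $\lceil L\rceil$. This is exact if
$\per(A)=1$. Otherwise $1-\delta\ge 2^{-2\delta}\ge\per(A)^{-\epsilon/2}$, and
so $L\ge \per(A)^{1-\epsilon}$. The last claim follows from the bound on $F$.
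\end{proof}

For matrices whose entropy is linear in $n$ or larger, the estimate of
\cite{KLM} remains the better one. Ours gives a nontrivial estimate at every
size of the entropy. A factor $\exp\{O(1+H(A)^{1-c})\}$ with $c>0$ would
already settle the case $p=1$, by taking many diagonal copies of $A$ as in
\cite{LSW}.

\subsection{Upper bounds with nearly optimal entropy}

Let $G$ be a bipartite graph. We identify a perfect matching $\sigma$ with its
indicator vector and write $\PM$ for the convex hull of these vectors. It
consists of the nonnegative edge weightings with sum $1$ at every vertex. For
$P\in\PM$, let $S(P)$ be the largest entropy of a random perfect matching with
expectation $P$. The function $S$ is concave, and for all real edge weights $w$
\begin{equation}\label{eq:gibbs}
\log\sum_\sigma \ee^{\langle w,\sigma\rangle}
=\max_{P\in\PM}\big\{S(P)+\langle w,P\rangle\big\}.
\end{equation}

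For an affine function $\ell$, the inequality
$\sum_\sigma \ee^{-\ell(\sigma)}\le1$ is an upper bound for a permanent. By
\eqref{eq:gibbs} it is equivalent to $\ell\ge S$ on $\PM$. Our main tool
produces such a bound that is nearly tight at any prescribed point.

\begin{theorem}\label{thm:upper}
Let $G$ be a simple bipartite graph with $m$ edges and maximum degree at most
$3$. Let $P\in\PM$ be a rational point whose coordinates are at least
$\rho>0$. Given an integer $k\ge10$ and $0<\delta<1$, one can deterministically
compute a rational affine function $\ell$ such that
\[
\sum_\sigma \ee^{-\ell(\sigma)}\le 1
\qquad\text{and}\qquad
\ell(P)\le \big(1+O(1/k)\big)S(P)+\delta .
\]
The coefficients of $\ell$ are at most $\ee^{O(k)}\poly(m,1/\rho)$ in absolute
value. The running time is $\exp\exp\exp\{O(k)\}$ times a fixed polynomial in
$1/\rho$, $1/\delta$ and the bit length of $P$.
\end{theorem}

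All constants implied by $O(\cdot)$ are absolute.

We briefly describe the method and its sources. There are two reasons why
$S(P)$ can be much smaller than the number of vertices. A long path may carry a
single bit, and most vertices may lie on edges that are almost always used. We
shorten the paths, and we treat the nearly frozen part of the graph as a Poisson
process of walks, using the loop measure (see \cite{LeJan}). What remains is a
graph whose size is proportional to $S(P)$. To this graph we apply the approach
of \cite{DJ,KLM}, which is to optimize a sum over all matchings and to evaluate
it by correlation decay.

To show that little is lost we need a lower bound on $S(P)$. It is proved in
Section~\ref{sec:lower} and extends the Bethe bound of Schrijver and Gurvits
\cite{Sch,Gur}. The idea of proving such bounds one edge at a time comes from
\cite{AO,SV}.

\section{A lower bound on $S(P)$}\label{sec:lower}

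We write $H$ for entropy and $h$ for the binary entropy function. For a vertex
$v$, let $P_v$ be the distribution that $P$ defines on the edges at $v$.

In a \emph{selection}, every vertex picks one incident edge. For an edge $e$,
let $X_e$ and $Y_e$ be the indicators that its left and its right endpoint pick
$e$. Perfect matchings are the selections with $X_e=Y_e$ for all $e$. A random
selection \emph{has marginals $P$} if $\E X_e=\E Y_e=P_e$ for all $e$. The next
theorem says that disagreements can be removed at a cost which is paid
separately for each edge.

\begin{theorem}\label{thm:round}
Let $\xi$ be a random selection in a bipartite graph, with marginals $P\in\PM$,
and let $d_e=\Pr(X_e\ne Y_e)$. Suppose that $H(Y\mid X)\le g_e$ for every pair
of random bits with $\E X=\E Y=P_e$ and $\Pr(X\ne Y)\le d_e$. Then
\[
S(P)\ \ge\ H(\xi)-\sum_e g_e .
\]
\end{theorem}

One may always take $g_e=h(P_e)$, or $g_e=\max_{0\le x\le d_e}h(x)$. In
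particular, an edge with $d_e=0$ costs nothing.

\begin{proof}
Let $V(d)$ be the largest entropy of a random selection with marginals $P$ and
with $\Pr(X_f\neq Y_f)\le d_f$ for all $f$. Then $V(0)=S(P)$. Fix an edge $e$
and obtain $d'$ from $d$ by replacing $d_e$ with $0$. It suffices to prove
$V(d')\ge V(d)-g_e$, since this step can be applied to the edges in turn.

For real numbers $\alpha_f,\beta_f$ and $\lambda_f\ge0$, put
\[
C_f=\alpha_fX_f+\beta_fY_f+\lambda_f\mathbf 1_{X_f\ne Y_f},
\qquad r_f=(\alpha_f+\beta_f)P_f+\lambda_fd'_f .
\]
By the minimax theorem, $V(d')$ is the infimum, over these multipliers, of
\[
U=\log\sum_{\text{selections}}\exp\Big\{-\sum_fC_f\Big\}+\sum_f r_f .
\]
Fix the multipliers. Let $r=\sum_{f\ne e}r_f$, and let $Z_{ab}$ be the sum of
$\exp\{-\sum_{f\neq e}C_f\}$ over the selections with $(X_e,Y_e)=(a,b)$. We
claim that
\begin{equation}\label{eq:HL}
Z_{10}Z_{01}\le Z_{00}Z_{11}.
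\end{equation}

To see this, form a bipartite graph $G'$ as follows. Delete $e$, whose left and
right endpoints we call $i$ and $j$. Replace every other edge $f$ by a path of
three edges with weights $\ee^{-\alpha_f}$, $1-\ee^{-2\lambda_f}$,
$\ee^{-\beta_f}$. Give the two new vertices weight $\ee^{-\lambda_f}$, and give
the old vertices weight $0$. The weight of a matching is the product of the
weights of its edges and of the vertices it leaves unmatched. Then
$Z_{00},Z_{10},Z_{01},Z_{11}$ are the total weights of the matchings of $G'$,
$G'-i$, $G'-j$, $G'-i-j$, and \eqref{eq:HL} is an inequality of Heilmann and
Lieb \cite{HL}. Its proof is short. Given a matching of $G'-i$ and a matching
of $G'-j$, exchange their edges along the alternating path that starts at $i$.
This path enters right vertices only through edges of the second matching, so it
avoids $j$. We get a matching of $G'$ and a matching of $G'-i-j$. The map is
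injective and preserves the product of the weights.

Now take a selection attaining $V(d)$, and let $\pi$ be the law of $(X_e,Y_e)$
for it. We have $\pi_{10}=\pi_{01}$ and $\E\sum_{f\ne e}C_f\le r$. The Gibbs
inequality, applied for each value of $(X_e,Y_e)$, and then \eqref{eq:HL} give
\[
V(d)\le H(\pi)+\sum_{a,b}\pi_{ab}\log Z_{ab}+r
\le H(\pi)+(1-P_e)\log Z_{00}+P_e\log Z_{11}+r .
\]
On the other hand, with $s=\alpha_e+\beta_e$,
\[
U\ge\log\big(Z_{00}+\ee^{-s}Z_{11}\big)+sP_e+r
\ge h(P_e)+(1-P_e)\log Z_{00}+P_e\log Z_{11}+r .
\]
Since $H(\pi)-h(P_e)=H(Y_e\mid X_e)\le g_e$, we obtain $U\ge V(d)-g_e$.
\end{proof}

We will build selections by the following operation. Suppose that one endpoint
of $e$ has made its pick, with the correct distribution. To \emph{propagate}
along $e$, let the other endpoint $v$ pick $e$ if the first one did, and
otherwise let it pick $f\ne e$ with probability $P_f/(1-P_e)$. Then the pick of
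$v$ has law $P_v$, we have $d_e=0$, and the entropy increases by
$H(P_v)-h(P_e)$.

From now on $G$ has maximum degree at most $3$. Let $a_v\ge b_v\ge c_v$ be the
entries of $P_v$, padded with zeros if necessary. Define
\begin{align*}
M_v&=H(P_v)-h(a_v)=b_v\log\frac{b_v+c_v}{b_v}+c_v\log\frac{b_v+c_v}{c_v},\\
I_v&=h(b_v)+h(c_v)-H(P_v)=\int_0^{b_v}\!\!\int_0^{c_v}\frac{dy\,dx}{1-x-y}.
\end{align*}
Since $h(x)\ge 2x\log2$ for $x\le1/2$, we have
\begin{equation}\label{eq:MI}
M_v\ge 2c_v\log 2,\qquad
I_v\le \frac{b_vc_v}{a_v}\le\frac34\cdot\frac{b_v}{a_v}\,M_v .
\end{equation}

\begin{corollary}\label{cor:bethe}
$\displaystyle S(P)\ \ge\ \sum_vH(P_v)-\sum_eh(P_e)\ \ge\ \frac18\sum_vM_v$.
\end{corollary}

\begin{proof}
The first inequality is the Bethe bound \cite{Gur}. It is the case of
Theorem~\ref{thm:round} in which the vertices pick independently. The middle
expression equals $\frac12\sum_v(M_v-I_v)$, so the second inequality follows
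from \eqref{eq:MI}.
\end{proof}

\section{An upper bound on $S(P)$}\label{sec:upper}

Fix $G$, $P$ and $k$ as in Theorem~\ref{thm:upper}, and write $S=S(P)$.

\subsection{Three kinds of edges}

Given a threshold $0<t\le1/4$, call an edge \emph{light} if $P_e<t$,
\emph{frozen} if $P_e>1-t$, and \emph{medium} otherwise. A vertex is
\emph{active} if it lies on no frozen edge. Every edge adjacent to a frozen edge
is light, and every active vertex lies on a medium edge. Let $N_v$ be the total
weight of the light edges at $v$, and let $N(t)$ be the sum of $N_v$ over the
active vertices.

The edge of weight $b_v$ contributes to $N(t)$ at $v$ exactly when
$b_v<t\le b_v+c_v$, and similarly for $c_v$. Therefore
\[
\int_0^{1/4}N(t)\,\frac{dt}{t}\le\sum_vM_v\le 8S .
\]
The integral of $1/(t\log(1/t))$ over $[2^{-k3^k},2^{-k}]$ is $k\log 3$. We fix
$t$ to minimize $N(t)\log(1/t)$ on this interval. The minimum is attained at
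$2^{-k}$ or at one of the numbers $b_v$, $c_v$, $b_v+c_v$, so it is easy to
find. With $N=N(t)$ and $u=\log(1/t)$ we have
\begin{equation}\label{eq:t}
uN\le 8S/k,\qquad u\ge k\log2,\qquad tu=O(1/k).
\end{equation}

Let $K$ be the graph formed by the active vertices and the medium edges.
\emph{Mark} every vertex of degree $1$ or $3$ in $K$, and one vertex in each
component of $K$ that is a cycle. Let $R$ be the number of marked vertices.

\begin{lemma}\label{lem:R}
$tR=O(S)$.
\end{lemma}

\begin{proof}
A vertex of degree $3$ has $M_v\ge t$ by \eqref{eq:MI}, and a vertex of degree
$1$ has $N_v\ge t$. At most $2N/t$ cycle components have $\sum_v N_v\ge t/2$.
All these account for $O(S/t)$ marks.

Let $z$ be the number of remaining cycle components. In each of them choose an
edge $e$, let one endpoint $v$ of $e$ pick according to $P_v$, and propagate
along all the other edges of the cycle. The cycle is even, so $X_e=Y_e$ unless
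one of its vertices picks a light edge. Hence $d_e\le t/2$. Treat different
cycles, and all other vertices of $G$, independently.
Theorem~\ref{thm:round} and Corollary~\ref{cor:bethe} give
\[
S\ge\sum_vH(P_v)-\sum_eh(P_e)+z\big(h(t)-h(t/2)\big)\ge zt/2. \qedhere
\]
\end{proof}

\subsection{The bound}

The bound is a product of two factors, one for the medium edges and one for the
light edges.

The marked vertices cut $K$ into at most $3R/2$ \emph{segments}. These are
paths, possibly closed, with marked ends and unmarked interior. Orient each
segment. If its edges are $e_1,\dots,e_r$ with $r>4$, shorten it to the path
$e_1,e_2,e_r$ when $r$ is odd, and to $e_1,e_2,e_3,e_r$ when $r$ is even. The
result is a simple bipartite graph $J$ with $O(R)$ vertices and maximum degree
at most $3$. We regard $E(J)$ as a subset of $E(K)$. Put $T=80\lceil u\rceil$
and
\[
Z(\theta)=\sum_{\tau}\exp\Big\{-\sum_{e\in\tau}\theta_e\Big\},\qquad
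\Phi_1=\min_{\theta\in[-T,T]^{E(J)}}
\Big\{\log Z(\theta)+\sum_{e\in E(J)}\theta_eP_e\Big\},
\]
where $\tau$ runs over all matchings of $J$, perfect or not.

Next we turn the light edges into the arcs of a directed multigraph. Its
\emph{nodes} are the frozen edges and one extra node $o$. A vertex of $G$
belongs to its frozen edge if it has one, and to $o$ if it is active. A light
edge is an arc from the node of its left endpoint to the node of its right
endpoint. The weights $P_e$ form a circulation on these arcs.

An \emph{excursion} is a walk from $o$ to $o$ with no other visit to $o$. A
\emph{loop} is a closed walk avoiding $o$, taken up to rotation. Let $\Gamma$ be
the set of excursions and loops of length between $1$ and $m$. Let
$\sym(\gamma)$ be the number of rotations that fix $\gamma$, with
$\sym(\gamma)=1$ for an excursion. For positive arc weights $y$, let
$y(\gamma)$ be their product along $\gamma$, and put
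\[
W(y)=\sum_{\gamma\in\Gamma}\frac{y(\gamma)}{\sym(\gamma)},\qquad
\Phi_2=\inf_{y}\Big\{W(y)-\sum_{e\text{ light}}P_e\log y_e\Big\}.
\]

Finally, let $\nu(\sigma)$ be the number of active vertices that $\sigma$
matches by a light edge. This is a linear function of $\sigma$, and $\nu(P)=N$.

\begin{lemma}\label{lem:valid}
For $\theta\in[-T,T]^{E(J)}$ and positive $y$, define the affine functions
\[
\ell_1(\sigma)=\log Z(\theta)+\sum_{e\in E(J)}\theta_e\sigma_e+4T\nu(\sigma),
\qquad
\ell_2(\sigma)=W(y)-\sum_{e\text{ \rm light}}\sigma_e\log y_e .
\]
Then $\sum_\sigma \ee^{-\ell_1(\sigma)-\ell_2(\sigma)}\le1$. Moreover,
$\Phi_1\ge-4TN$.
\end{lemma}

\begin{proof}
Say that $\sigma$ \emph{hits} a segment if it matches an interior vertex of the
segment by a light edge. At most $\nu(\sigma)$ segments are hit, and $\sigma$
alternates along the others. Let $\tau(\sigma)$ consist of the edges of
$\sigma\cap E(J)$ in the segments that are not hit. This is a matching of $J$,
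and it omits at most $4\nu(\sigma)$ edges of $\sigma\cap E(J)$. Hence
\begin{equation}\label{eq:l1}
\ee^{-\ell_1(\sigma)}\le
\frac1{Z(\theta)}\exp\Big\{-\sum_{e\in\tau(\sigma)}\theta_e\Big\}.
\end{equation}
In particular $\ell_1\ge0$ on $\PM$, which gives $\Phi_1+4TN\ge0$.

The light edges of $\sigma$ and the matching $\tau(\sigma)$ together determine
$\sigma$. Indeed, the light edges determine which frozen edges are used. They
also determine $\sigma$ on a segment as soon as it is known on one edge of the
segment. Such an edge is supplied by $\tau(\sigma)$ if the segment is not hit,
and by the vertex matched by a light edge otherwise.

At each node other than $o$, the matching $\sigma$ uses either no arc, or one
incoming and one outgoing arc. So its light edges split into distinct simple
excursions and simple loops. The sum of $\prod_e y_e$ over all possible sets of
light edges is therefore at most
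$\prod_{\gamma\text{ simple}}(1+y(\gamma))\le \ee^{W(y)}$. Together with
\eqref{eq:l1}, this proves the lemma.
\end{proof}

\subsection{The bound is nearly tight}

Call $P'\in\PM$ a \emph{thinning} of $P$ if $P'_e=P_e$ for all edges with an
active endpoint and $P'_e\le P_e$ for all light edges. For an arc $e$ leaving
$o$, put $Q_e=P'_e$. For an arc $e$ leaving another node, let $Q_e$ be $P'_e$
divided by the total $P'$-weight of the arcs leaving that node, with $0/0=0$.
Define
\[
\Psi(P')=\sum_{e\text{ light}}P'_e\log\frac1{Q_e}.
\]

\begin{proposition}\label{pro:medium}
Every thinning $P'$ of $P$ satisfies $\Phi_1\le S(P')-\Psi(P')+O(S/k)$.
\end{proposition}

\begin{proposition}\label{pro:light}
The infimum defining $\Phi_2$ is attained at a point with all $y_e\le1$. There
is a thinning $P'$ of $P$ such that
$(1-2t)\,\Phi_2\le S-S(P')+\Psi(P')+O(S/k)$.
\end{proposition}

We prove the first proposition now, and the second in the Appendix.

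\begin{proof}[Proof of Proposition~\ref{pro:medium}]
We construct a selection with marginals $P'$ and apply
Theorem~\ref{thm:round}. We repeatedly use the following case of the Gibbs
inequality:
\begin{equation}\label{eq:h}
h(x)\le x\log(1/t^2)+\log(1+t^2)\le 2ux+t^2 .
\end{equation}

By the Gibbs variational principle and the minimax theorem, there is a random
matching $\tau$ of $J$ with
\[
\Phi_1=H(\tau)-TD,\qquad D=\sum_{e\in E(J)}\big|\Pr(e\in\tau)-P_e\big| .
\]
For a marked vertex $v$, let $\tau_v$ be the edge of $\tau$ at $v$, or the
symbol $*$ if there is none. Let $\zeta_v$ be a random variable equal to each
medium edge $e$ at $v$ with probability $P_e$, and to $*$ with probability
$N_v$. Couple each $\zeta_v$ optimally with $\tau_v$, so that
$\sum_v\Pr(\zeta_v\ne\tau_v)\le2D$. If $\zeta_v\neq *$, let $v$ pick $\zeta_v$.
Otherwise let it pick a light edge $e$ with probability $P_e/N_v$. Then
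propagate from the first vertex of each segment through its interior. This
defines the picks $\xi_0$ of all active vertices, with the correct marginals.

Call a segment \emph{faulty} if
\begin{itemize}
\item[(a)] $\zeta_v\ne\tau_v$ at one of its ends, or
\item[(b)] an interior vertex of the shortened segment is unmatched in $\tau$, or
\item[(c)] an interior vertex of the original segment picks a light edge.
\end{itemize}
The expected number of segments of type (a) is at most $6D$, and of type (c) at
most $N$. For type (b), note that $P_{e_i}+P_{e_{i+1}}=1-N_v$, where $v$ is the
vertex between these edges. Hence, for odd $j-i$, the number
$|1-P_{e_i}-P_{e_j}|$ is at most the sum of $N_v$ over the vertices between
$e_i$ and $e_j$. So the expected number of segments of type (b) is at most
$N+2D$. If $q_s$ is the probability that the segment $s$ is faulty, we get
$\sum_sq_s\le8D+2N$.

On a segment that is not faulty, both $\tau$ and the picks alternate, starting
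from the value of $\zeta$ at the first vertex. This has two consequences.
First, each of the at most four edges of $J$ in $s$ has its status in $\tau$
predicted by $\zeta$ with error probability at most $q_s$. By \eqref{eq:h},
\[
H(\zeta)\ge H(\tau)-H(\tau\mid\zeta)\ge H(\tau)-4\sum_s(2uq_s+t^2).
\]
Second, the last edge $e$ of $s$ has $d_e\le q_s$, and its other edges have no
disagreements. So we may take $g_e=2uq_s+t^2$ for the last edge and $g_e=0$ for
the others.

We now count the entropy added after $\zeta$. A marked vertex $v$ adds
$\sum P_e\log(N_v/P_e)$, where the sum is over the light edges at $v$, and
$N_v\log(1/N_v)\le2uN_v+t^2$ by \eqref{eq:h}. An interior vertex adds at least
$\sum P_e\log(t/P_e)$, because it is reached along an edge of weight at most
$1-t$. Since $T\ge80u$, we obtain
\begin{equation}\label{eq:active}
H(\xi_0)-\sum_{e\text{ medium}}g_e\ \ge\
\Phi_1+\sum_{v\text{ active}}\ \sum_{\substack{e\ni v\\ e\text{ light}}}
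P_e\log\frac1{P_e}-O(uN+t^2R).
\end{equation}

It remains to treat the frozen edges. For each of them independently, let its
left endpoint $i$ pick according to $P'_i$, and propagate to its right endpoint
$j$. For every light edge take $g_e=h(P'_e)$, and charge this cost to the right
endpoint of $e$. The entropy of the pair $i,j$ minus the charges at $j$ is
\[
\big(H(P'_i)-h(P'_{ij})\big)-
\Big(\sum_{\substack{e\ni j\\ e\text{ light}}}h(P'_e)-H(P'_j)\Big).
\]
The first bracket is the contribution to $\Psi(P')$ of the arcs leaving this
node. The second is at most $I_j$, by the integral formula for $I_j$, and
$I_j\le tM_j$ by \eqref{eq:MI}. In \eqref{eq:active}, the terms of the left
active vertices are the contribution to $\Psi(P')$ of the arcs leaving $o$. The
terms of the right active vertices pay their charges up to a total of $N$,
because $h(x)\le x\log(1/x)+x$. Theorem~\ref{thm:round} now gives
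\[
S(P')\ge\Phi_1+\Psi(P')-O\Big(uN+t^2R+t\sum_vM_v\Big).
\]
The error is $O(S/k)$ by \eqref{eq:t}, Lemma~\ref{lem:R} and
Corollary~\ref{cor:bethe}.
\end{proof}

\section{Proofs of the main results}

We need one known algorithm. It is based on the correlation decay method of
\cite{BGKNT}.

\begin{theorem}[\cite{KLM}]\label{thm:KLM}
Let a bipartite graph on $r$ vertices have positive rational edge weights whose
sum at every vertex is at most $\Lambda$, where $\Lambda\ge1$. Weight each
matching by the product of its edge weights. For $0<\eta<1/4$, one can
deterministically compute the logarithm of the total weight of all matchings
within additive error $\eta r$, and the probability of each edge within relative
error $\eta$. The time is $\exp\{O(\sqrt\Lambda\log^2(\Lambda/\eta))\}$ times a
fixed polynomial in the input length.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Adding Propositions~\ref{pro:medium} and~\ref{pro:light} gives
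$\Phi_1+(1-2t)\Phi_2\le S+O(S/k)$. We have $TN=O(S/k)$ by \eqref{eq:t}. Since
$\Phi_1\ge-4TN$, it follows that $\Phi_2=O(S)$, and hence that
\[
\Phi_1+4TN+\Phi_2\le\big(1+O(1/k)\big)S .
\]
We take $\ell=\ell_1+\ell_2$ from Lemma~\ref{lem:valid}, with its coefficients
rounded upward. Since $t^2R=O(S/k)$, it suffices to solve the minimization
problem for $\Phi_1$ within $O(t^2R)$, and the one for $\Phi_2$ within
$\delta/2$.

The first objective is convex. Its partial derivative in $\theta_e$ is $P_e$
minus the probability of $e$ under the edge weights $\ee^{-\theta}$. Apply
Theorem~\ref{thm:KLM} with $\Lambda=4\ee^T$ and $\eta=t^2/T$, rounding the
weights to rationals. This gives the gradient within $O(\eta)$ in each
coordinate, and $\log Z(\theta)$ within $O(\eta R)$. Run
$\lceil\eta^{-2}\rceil$ steps of projected gradient descent on the box and
average the iterates. The objective at the resulting point is within
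$O(T\eta R)=O(t^2R)$ of the minimum. The time is a polynomial times
$\exp\{t^{-O(1)}\}$, and $1/t\le2^{k3^k}$.

The second objective is a convex function of the variables $\log(1/y_e)$. It is
evaluated by matrix multiplication. For instance, the loops contribute
$\sum_{j\le m}\tr(Y^j)/j$, where $Y$ is the weighted adjacency matrix of the
nodes other than $o$. The choice $y_e=1/(2m)$ shows that
$\Phi_2\le1+m\log(2m)$. So the minimizer in Proposition~\ref{pro:light} lies in
the box
\[
0\le\log(1/y_e)\le \big(1+m\log(2m)\big)/\rho ,
\]
and the ellipsoid method \cite{GLS} solves the problem in polynomial time. The
sizes of the two boxes give the stated bound on the coefficients of $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By decreasing $p$ and $\delta$ we may assume that $1/(p-1)$ and $1/\delta$ are
integers. Start with the weighted bipartite graph of the positive entries of
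$A$. Replace each vertex of degree $d>3$ by a path
$v_1,v'_1,v_2,\dots,v'_{d-1},v_d$ with edge weights $1$, and attach its $i$-th
edge to $v_i$. This standard operation gives a weight-preserving bijection
between perfect matchings. Delete the edges that lie in no perfect matching.
Let $G$ be the resulting graph, $m$ its number of edges, and $w$ the vector of
logarithms of its edge weights. By \eqref{eq:gibbs},
\[
\log\per_p(A)=\max_{P\in\PM}\psi(P),\qquad
\text{where }\ \psi(P)=S(P)/p+\langle w,P\rangle .
\]

Choose one perfect matching through each edge, and let $P^\circ$ be their
average. Let $B_0$ be an integer of polynomial size with
$B_0\ge m(1+\|w\|_\infty)$, and put
$\PM^\circ=(1-\delta/B_0)\PM+(\delta/B_0)P^\circ$. The points of $\PM^\circ$
have coordinates at least $\rho=\delta/(mB_0)$. The function $\psi$ is concave
and varies by at most $B_0$ on $\PM$. So its maximum on $\PM^\circ$ is at least
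$\log\per_p(A)-\delta$.

Choose $k=O(1/(p-1))$ so that the factor $1+O(1/k)$ in
Theorem~\ref{thm:upper} is at most $p$. Given $P\in\PM^\circ$, compute $\ell$.
Round the coefficients of $\ell/p+\langle w,\cdot\rangle$ upward to multiples
of $\delta/(m+1)$, changing each by at most $2\delta/(m+1)$. We get an affine
function $\varphi_P$ with
\begin{equation}\label{eq:phi}
\varphi_P\ge\psi\ \text{ on }\PM,\qquad
\varphi_P(P)\le S(P)+\langle w,P\rangle+3\delta\le\log\per(A)+3\delta .
\end{equation}
The norm of its gradient is at most an integer
$B=\ee^{O(k)}\poly(B_0,1/\delta)$.

Put $\alpha=\delta/B^2$ and $s_0=mB^2/\delta^2$. For $s=1,\dots,s_0$, let
$P^{(s)}$ be the point of $\PM^\circ$ that maximizes
$\alpha\sum_{r<s}\varphi_{P^{(r)}}(P)-\|P\|_2^2/2$. This is a convex quadratic
program. Its data have polynomial bit length, because the coefficients of all
the functions $\varphi$ have a common denominator. The regret bound for this
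rule \cite[Theorem~2.11]{SS} states that for every $P\in\PM^\circ$
\[
\frac1{s_0}\sum_{s}\Big(\varphi_{P^{(s)}}(P)-\varphi_{P^{(s)}}(P^{(s)})\Big)
\le\frac{m}{2\alpha s_0}+\alpha B^2\le2\delta .
\]
Together with \eqref{eq:phi}, this shows that
$V=\max_s\varphi_{P^{(s)}}(P^{(s)})$ satisfies
\[
\log\per_p(A)-3\delta\le V\le\log\per(A)+3\delta .
\]
Return a rational number $L$ between $\ee^{V-4\delta}$ and $\ee^{V-3\delta}$.
Running the algorithm with $\delta/7$ in place of $\delta$ proves the theorem.
\end{proof}

\section{Appendix: Proof of Proposition~\ref{pro:light}}

Let $n_e(\gamma)$ be the number of times that $\gamma\in\Gamma$ uses the arc
$e$. The circulation $P$ is strictly positive. Subtract from it a small multiple
of $\sum_\gamma n(\gamma)$, and decompose the remainder into simple cycles. This
writes it as $\sum_\gamma\alpha_\gamma n(\gamma)$ with all $\alpha_\gamma>0$.
The objective defining $\Phi_2$ is then
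\[
\sum_\gamma\Big(\frac{y(\gamma)}{\sym(\gamma)}-\alpha_\gamma\log y(\gamma)\Big).
\]
This is a coercive function of the vector $(\log y(\gamma))_\gamma$, which
ranges over a linear space. So a minimizer $y$ exists. Put
$\kappa_\gamma=y(\gamma)/\sym(\gamma)$. The first order conditions give
\begin{equation}\label{eq:opt}
\sum_\gamma\kappa_\gamma n_e(\gamma)=P_e\ \text{ for every arc }e,\qquad
\Phi_2=\sum_\gamma\kappa_\gamma\log\frac{\ee}{y(\gamma)} .
\end{equation}
Since $\sym(\gamma)$ divides $n_e(\gamma)$, we have $y(\gamma)<t$ for all
$\gamma$. In particular, the arc lengths $\log(1/y_e)$ have no negative cycle.
Adding differences of suitable node potentials makes them all nonnegative,
without changing any $y(\gamma)$. This proves the first claim.

We divide the loops into three classes. The \emph{inflow} of a simple loop $C$
is the total $P$-weight of the arcs that are not in $C$ and end at a node of
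$C$. A simple loop is \emph{good} if its inflow is at most $1/4$. A
\emph{power} is a simple loop repeated $j\ge2$ times. All other loops are
\emph{bad}.

Let $P'$ be obtained from $P$ by doing the following for every good loop $C$:
subtract $\kappa_C$ from its arcs and add $\kappa_C$ to the frozen edges that are
its nodes. By \eqref{eq:opt}, $P'$ is a thinning of $P$. Write
\[
\Sigma=\sum_{C\text{ good}}\kappa_C\log\frac{\ee}{\kappa_C}.
\]
The second claim of the proposition is the sum of the next two lemmas.

\begin{lemma}
$(1-2t)\,\Phi_2\le\Sigma+\Psi(P')+O(S/k)$.
\end{lemma}

\begin{proof}
All terms of the sum for $\Phi_2$ in \eqref{eq:opt} are positive. The good loops
contribute $\Sigma$. The powers of a simple loop of weight $z<t$ contribute at
most $\sum_{j\ge2}z^j\log(\ee/z)\le 2tz\log(\ee/z)$, so all powers together
contribute at most $2t\Phi_2$. It remains to treat excursions and bad loops.

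Let $x\ne o$ be a node, and let $v$ be its right endpoint. At most two arcs
$e,e'$ enter $x$, and their weights are $b_v$ and $c_v$. Put $\beta_x=b_vc_v$,
and let $n_x(\gamma)$ be the number of visits of $\gamma$ to $x$. We claim that
the weight of each bad loop can be distributed among its nodes, say
$\kappa_\gamma=\sum_x\kappa_{\gamma,x}$, so that
\begin{equation}\label{eq:root}
\sum_{\gamma\text{ bad}}\kappa_{\gamma,x}\,n_x(\gamma)\le10\beta_x
\quad\text{for every }x .
\end{equation}

For a simple bad loop, distribute the weight in proportion to the inflow at its
nodes. If the loop enters $x$ by $e$, then
$\kappa_{\gamma,x}\le4\kappa_\gamma P_{e'}$. By \eqref{eq:opt}, these loops
contribute at most $8\beta_x$ to \eqref{eq:root}.

A bad loop that is not simple enters some node $x$ by both $e$ and $e'$, since
otherwise it would be a power. Give its whole weight to one such node. Then
$n_x(\gamma)\le2n_e(\gamma)n_{e'}(\gamma)$. Let $\Omega_e$ be the set of walks
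from $x$ to $x$ that avoid $o$, have length at most $m$, and end with $e$. A
loop $\gamma$ has $n_e(\gamma)/\sym(\gamma)$ distinct rotations in $\Omega_e$.
Therefore $\sum_{\omega\in\Omega_e}y(\omega)\le P_e$, and
\[
\sum_{\text{loops }\gamma}\kappa_\gamma n_e(\gamma)n_{e'}(\gamma)
=\sum_{\omega\in\Omega_e}y(\omega)\,n_{e'}(\omega)\le P_{e'}P_e=\beta_x .
\]
The inequality follows by cutting $\omega$ after an occurrence of $e'$, which
maps injectively into $\Omega_{e'}\times\Omega_e$. This proves \eqref{eq:root}.

Let $Q(\gamma)$ be the product along $\gamma$ of the numbers $Q_e$ defined by
$P'$. At each node other than $o$, the outgoing values of $Q$ sum to at most
$1$. Hence the sum of $Q(\gamma)$ over the excursions is at most $N$. Likewise,
for each $j\ge1$, its sum over the loops with exactly $j$ visits to $x$ is at
most $1$. We apply the inequality
\[
\kappa\log(\ee/\kappa)\le\kappa\log(1/q)+q
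\]
with $(\kappa,q)=(\kappa_\gamma,Q(\gamma))$ for each excursion, and with
$(\kappa,q)=(\kappa_{\gamma,x},\,\beta_x2^{-n_x(\gamma)}Q(\gamma))$ for each
nonzero share of a bad loop. Note that $\kappa_{\gamma,x}\le y(\gamma)$, and
that excursions and bad loops together put weight at most $P'_e$ on each arc
$e$. Using \eqref{eq:root}, we find that they contribute to $\Phi_2$ at most
\[
\Psi(P')+N+\sum_x\Big(\beta_x+10\beta_x\log\frac2{\beta_x}\Big).
\]
Finally, $b_v<t$ and \eqref{eq:MI} give
\[
\beta_x\le\beta_x\log\frac1{\beta_x}
=b_vc_v\log\frac{b_v}{c_v}+2c_vb_v\log\frac1{b_v}=O(tu\,M_v).
\]
The lemma follows from \eqref{eq:t} and Corollary~\ref{cor:bethe}.
\end{proof}

\begin{lemma}
$\Sigma\le S-S(P')+O(S/k)$.
\end{lemma}

\begin{proof}
Say that a good loop is \emph{present} in a perfect matching if the matching
contains all its arcs, and \emph{free} if the matching contains all its frozen
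edges. A free loop can be switched, along the corresponding alternating cycle,
so that it becomes present.

Suppose that $C$ is not free. Start at a node of $C$ whose frozen edge is unused
and follow the matching backwards. Either $C$ is present, or the matching uses an
arc that is not in $C$ and ends on $C$. So for any random perfect matching whose
marginals on the light edges are at most $P$,
\begin{equation}\label{eq:free}
\Pr(C\text{ is free})\ge1-t-1/4\ge1/2 .
\end{equation}

Let $\sigma'$ have expectation $P'$ and entropy $S(P')$. Go through the good
loops in a fixed order. If $C$ is free in the current matching, switch it with
probability $\kappa_C/\Pr(C\text{ is free at this step})$. The marginals on the
light edges never exceed $P$, so by \eqref{eq:free} this probability is at most
$2\kappa_C$. Let $\mathcal C$ be the set of switched loops and $\sigma$ the final
matching. Each good loop $C$ lies in $\mathcal C$ with probability exactly
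$\kappa_C$. Hence $\E\sigma=P$, and
\[
H(\mathcal C\mid\sigma')\ge\sum_{C\text{ good}}\kappa_C\log\frac1{2\kappa_C}.
\]
Let $z$ be the expected number of good loops present in $\sigma'$. Given
$\sigma$, the pair $(\sigma',\mathcal C)$ is specified by a subset of the good
loops present in $\sigma$. The expected number of these loops is
$z+\sum_C\kappa_C$. Therefore
\begin{equation}\label{eq:add}
S\ge H(\sigma)\ge S(P')+\sum_{C\text{ good}}\kappa_C\log\frac1{4\kappa_C}-z\log2 .
\end{equation}

We now bound $z$. The point $P'$ lies in the relative interior of the face of
$\PM$ defined by its support. So the law of $\sigma'$ is proportional to a
product of positive edge weights, on all perfect matchings in this support. It
follows that if $C$ can be present in $\sigma'$, then switching it always
multiplies the probability of a matching by the same number. This number is
$\Pr(C\text{ is present})/\Pr(C\text{ is free})\le2t$. Thus a matching in which
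$j$ good loops are present has probability at most $(2t)^j$, and so
$S(P')\ge z\log(1/(2t))$.

Substituting this in \eqref{eq:add} and using $\kappa_C<t$, we get
$S\ge(1-3/u)\big(S(P')+\Sigma\big)$. Since $u\ge k\log2>6$, the lemma follows.
\end{proof}

\end{document}
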